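\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{unram}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\CH{\operatorname{CH}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\nr{\mathrm{nr}}

\begin{document}
\title[One-Cycles on Products of Elliptic Curves]
{The Integral Tate Conjecture for One-Cycles on Products of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Tate conjecture for one-cycles on every product of elliptic curves over a finite field of odd characteristic $p$, at every prime $\ell\ne p$. For three factors, this answers the prime-to-$p$ part of a question of Colliot-Th\'el\`ene and Kahn on unramified cohomology.
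\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety of dimension $n$ over a finite field $k$ of characteristic $p$, and let $\ell\neq p$ be a prime. The integral Tate conjecture for one-cycles asserts that the cycle map
\begin{equation}\label{cl}
\CH_1(X)\otimes\Z_\ell\longrightarrow H^{2n-2}(X,\Z_\ell(n-1))
\end{equation}
is surjective. The target is the \'etale cohomology of $X$ itself, not that of $\overline X=X_{\bar k}$. The conjecture underlies the local-global principle for zero-cycles over global function fields; see \cite{CT,CSz,Ti}. It has been open even for products of three elliptic curves. Our main theorem settles it for products of elliptic curves when $p$ is odd.

\begin{thmA}
Let $E_1,\dots,E_n$ be elliptic curves over a finite field of odd characteristic $p$, and let $X=E_1\times\dots\times E_n$. Then the map \eqref{cl} is surjective for every prime $\ell\ne p$.
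\end{thmA}

No conjecture is assumed, and $\ell=2$ is allowed. We do not treat $p=2$ or $\ell=p$.

Assuming the Tate conjecture for all surfaces, Schoen \cite{S1} proved the analogous statement over $\bar k$ for every $X$. For products of Jacobians, Beckmann and de Gaay Fortman \cite{BG} proved that statement unconditionally. It does not see the finite subgroup $H^1(k,H^{2n-3}(\overline X,\Z_\ell(n-1)))$, which is the whole difficulty in our case. Schoen \cite{S2} studied the Abel--Jacobi map to these groups, and deduced its surjectivity over $\bar k$ from the Tate conjecture, for $n\le4$, odd $p$ and almost all $\ell$. Scavia and Suzuki \cite{SS} have recently obtained results over finite fields for liftable varieties, again under the Tate conjecture for all surfaces. The unconditional results known to us concern varieties with few zero-cycles \cite{PS,CSc,Ti,TX}, and special threefolds that carry complex multiplication cycles, such as the cube of the Fermat cubic; see \cite{S2,SS}.

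We start from Tadokoro's determination \cite{Td} of Harris's harmonic volume \cite{H} for hyperelliptic curves. His idea is that a harmonic volume with values in a finite group is locally constant. It is therefore governed by monodromy, and it can be read off from an involution that acts by $-1$ on cohomology. We apply this to harmonic volumes modulo $\ell$. In a family of curves, such a volume is a character of the fundamental group of the base. For a pencil of curves that map to three elliptic curves, we prove that this character does not come from a modular curve. For odd $\ell$ the proof uses the sign of an involution. For $\ell=2$ it uses a version of Tadokoro's formula over a field that is not algebraically closed.

The Chebotarev theorem cannot be applied to this character, because the three elliptic curves are prescribed. Instead we move two of them in their isogeny classes. Over suitable fields with $Q$ elements, these classes are larger than any given multiple of $\sqrt Q$. This is just enough for the Cauchy--Schwarz inequality and Weil's bound to produce a curve with nonzero harmonic volume. The inequality is Vinogradov's method for bilinear sums. The size of isogeny classes was exploited, for a different problem, by Shankar and Tsimerman \cite{ST}.

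Colliot-Th\'el\`ene and Kahn \cite[Question 5.4]{CK} asked whether $H^3_\nr(X,\Q/\Z(2))$ vanishes for every smooth projective threefold over a finite field. The main theorem has the following consequence.

\begin{thmB}
Let $X$ be a product of three elliptic curves over a finite field of odd characteristic $p$, and let $\ell\ne p$. Then
$$H^3_\nr(X,\Q_\ell/\Z_\ell(2))=0,\qquad H^3_\nr(\overline X,\Q_\ell/\Z_\ell(2))=0,$$
and the $\ell$-primary torsion subgroup of $\CH^2(\overline X)$ is isomorphic to $(\Q_\ell/\Z_\ell)^{20}$.
\end{thmB}

In contrast, Gabber \cite{G} showed that $H^3_\nr$ is nonzero for a product of three very general complex elliptic curves.

\tableofcontents

\section{Preliminaries}
In this section we define harmonic volumes modulo $\ell$, relate them to the cycle map, and prove a fixed point formula. Throughout, $p$ is odd and cohomology is \'etale. We fix a primitive $\ell$-th root of unity in $\bar k$, and omit Tate twists modulo $\ell$ over any base that contains it.

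Let $E_1,E_2,E_3$ be elliptic curves over a $k$-scheme $S$, with each $E_i[\ell]$ constant. Put $H_i=\Hom(E_i[\ell],\F_\ell)$. Pushing out the $E_i[\ell]$-torsor $[\ell]:E_i\to E_i$ along $a\in H_i$ gives a class in $H^1(E_i,\F_\ell)$, which we also call $a$. It vanishes on the zero section. We regard elements of $H_1\otimes H_2\otimes H_3$ as trilinear forms on the groups $E_i[\ell]$.

\begin{defn}
Let $D\to S$ be a smooth projective curve with $S$-morphisms $\phi_i:D\to E_i$. Its \emph{harmonic volume} is the linear map
$$I_D:H_1\otimes H_2\otimes H_3\to H^1(S,\F_\ell),\qquad
a\otimes b\otimes c\mapsto\int_D\phi_1^*a\cup\phi_2^*b\cup\phi_3^*c,$$
where $\int_D:H^3(D,\F_\ell)\to H^1(S,\F_\ell)$ is the trace map.
\end{defn}

The map $I_D$ commutes with base change. It is a variant of the Galois-theoretic harmonic volume of Hain and Matsumoto \cite{HM}.

\begin{lem}\label{criterion}
Let $X=E_1\times E_2\times E_3$ over $k$. The map \eqref{cl} is surjective in each of the following cases.
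\begin{enumerate}
\item Two of the $E_i$ are supersingular.
\item For every nonzero $\alpha\in H_1\otimes H_2\otimes H_3$ there are a finite extension $K/k$, over which the $E_i[\ell]$ are constant, and a curve $D\to X_K$ with $I_D(\alpha)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
On an elliptic curve $E$, the correspondences $e_0=0\times E$, $e_2=E\times0$ and $e_1=\Delta-e_0-e_2$ are orthogonal idempotents with integer coefficients. The idempotents $e_{i_1}\otimes e_{i_2}\otimes e_{i_3}$ decompose $H^4(X,\Z_\ell(2))$ and preserve algebraic classes.

Suppose that some $i_j\ne1$, and let $A$ be the product of the other two curves. The corresponding summand is pulled back from $H^4(A,\Z_\ell(2))$ or pushed forward from $H^2(A,\Z_\ell(1))$. The first group is generated by points, because $H^1(k,T_\ell A)=A(k)\otimes\Z_\ell$ by Lang's theorem. The second is generated by divisors, by Tate's theorem \cite{Ta}.

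There remains the image of $e=e_1^{\otimes3}$. By the Hochschild--Serre sequence, it is
$$H^1(k,L)=L/(F-1)L,\qquad L=\Bigl(\bigotimes_{i=1}^3H^1(\overline E_i,\Z_\ell)\Bigr)(2),$$
where $F$ is Frobenius. For $K/k$ of degree $d$, the push-forward along $X_K\to X$ induces the corestriction. This is the natural surjection
\begin{equation}\label{cores}
L/(F^d-1)L\longrightarrow L/(F-1)L.
\end{equation}

(1) Say $E_2$ and $E_3$ are supersingular. Over some $K$, the Galois module $W=H^1(\overline E_2,\Z_\ell)\otimes H^1(\overline E_3,\Z_\ell(1))$ is trivial. Then $H^1(K,L)=H^1(K,T_\ell E_1)\otimes W$ is generated by products of zero-cycles on $E_1$ with divisors on $E_2\times E_3$. Now apply \eqref{cores}.

(2) Suppose that the algebraic classes form a proper submodule of $L/(F-1)L$. Then a nonzero homomorphism $\alpha:L/(F-1)L\to\F_\ell$ kills them. By Poincar\'e duality, $\alpha$ is an element of $H_1\otimes H_2\otimes H_3$. Choose $K$ and $D$ as in (2). The class $\alpha\in H^3(X_K,\F_\ell)$ is fixed by the symmetric correspondence $e$. Hence
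$$I_D(\alpha)=\int_{X_K}\alpha\cup[D]=\int_{X_K}\alpha\cup e[D]=\pm\alpha(e[D])$$
in $H^1(K,\F_\ell)=\F_\ell$. The image of $e[D]$ under \eqref{cores} is algebraic, so the right side is zero. This is a contradiction.
\end{proof}

\begin{lem}\label{fixed}
Let $\ell=2$, and let $S$ be the spectrum of a field $K$ containing $\sqrt{-1}$. Let $\iota$ be an involution of $D$ with finitely many fixed points, all rational over $K$. Suppose that $\phi_1\iota=\phi_1$, $\phi_2\iota=-\phi_2$ and $\phi_3\iota=-\phi_3$. Then
$$I_D(a\otimes b\otimes c)=\sum_{\iota R=R}b(\phi_2R)\,c(\phi_3R)\;a|_{\phi_1R},$$
where $a|_{\phi_1R}\in H^1(K,\F_2)$ is the restriction of $a$ to the point $\phi_1R$.
\end{lem}

\begin{proof}
We use the usual localization argument in equivariant cohomology for $G=\langle\iota\rangle$, with coefficients in $\F_2$. We have $H^*_G(S)=H^*(K)[\tau]$ with $\deg\tau=1$. Let $i$ be the inclusion of the fixed locus. Its normal bundle is the sign character. The first Chern class of this character is $\tau^2$, since $\sqrt{-1}\in K$.

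The group $G$ acts freely on the complement of the fixed locus, and there $\tau$ is nilpotent. Indeed, it is the class of a double cover, so $\tau^2$ is the Chern class of a line bundle on a curve. Thus, for $\omega\in H^3_G(D)$ and large $N$, the Gysin sequence gives $\tau^N\omega=i_*\theta$ for some $\theta$. Restricting to the fixed locus gives $\tau^Ni^*\omega=\tau^2\theta$. We take traces to $H_G^*(S)$ and cancel a power of $\tau$ to obtain
\begin{equation}\label{loc}
\tau^2\int_D\omega=\sum_{\iota R=R}\omega|_R.
\end{equation}

The automorphism $-1$ lifts to the torsor $[2]:E_i\to E_i$. It acts on the fibre over $P\in E_i[2]$ as translation by $P$. Therefore $\phi_1^*a\cup\phi_2^*b\cup\phi_3^*c$ has an equivariant lift $\omega$ with
$$\omega|_R=a|_{\phi_1R}\,\bigl(b(\phi_2R)\tau+b|_{\phi_2R}\bigr)\bigl(c(\phi_3R)\tau+c|_{\phi_3R}\bigr).$$
Compare the coefficients of $\tau^2$ in \eqref{loc}.
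\end{proof}

\begin{rem}
On a hyperelliptic curve, a class in $H^1(\F_2)$ is given by an even set of branch points not containing a chosen one. For a product of three such classes, the coefficient of $\tau^3$ in \eqref{loc} is the parity of the intersection of the three sets. This is the trilinear form of \cite[Lemma 5.5]{Td}.
\end{rem}

\section{The harmonic volumes of a pencil of bielliptic curves}
In this section we study one explicit pencil. Its quotient by $-1$ is one of Oguiso's elliptic fibrations on the Kummer surface of a product \cite{O}. Its members are double covers of genus three curves of the kind used in \cite{BST,HLP}.

\subsection{Two normal forms}
For $x,y\ne\pm1$, consider the elliptic curves
$$M_x:\ \eta^2=\xi(\xi^2+2x\xi+1),\qquad J_y:\ v^2=f^4-2yf^2+1.$$
The origin of $J_y$ is $(f,v)=(0,1)$, and $-1$ acts by $f\mapsto-f$. So $J_y[2]$ consists of the two points with $f=0$ and the two points with $f=\infty$. We call $(0,0)\in M_x$ and $(0,-1)\in J_y$ the \emph{marked points}. They have order two.

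\begin{lem}\label{normal}
Let $E$ be an elliptic curve over a finite extension $K$ of $k$ with $E[8]\subset E(K)$, and let $P\in E$ have order two. Then there are $K$-isomorphisms $E\cong M_x$ and $E\cong J_y$ that send $P$ to the marked points, where $x,y\in K\setminus\{\pm1\}$ and $y^2-1$ is a fourth power in $K$.
\end{lem}

\begin{proof}
Write $E$ as $\eta^2=\xi(\xi-\lambda_1)(\xi-\lambda_2)$ with $P=(0,0)$. When the $4$-torsion of such a curve is rational, all differences of roots are squares, by $2$-descent. This applies to $E$. It also applies to $E/\langle P\rangle$, whose roots are $0$ and $-(\sqrt{\lambda_1}\pm\sqrt{\lambda_2})^2$. Hence $\lambda_1-\lambda_2$ is a square and $\lambda_1\lambda_2$ is a fourth power.

Rescaling $\xi$ by a square, we can arrange $\lambda_1\lambda_2=1$, which gives $M_x$. We can instead arrange $\lambda_1-\lambda_2=4$, say $\lambda_1=2-2y$ and $\lambda_2=-2-2y$. Then $\xi=-2y+2(v+1)/f^2$, $\eta=2\xi/f$ defines the required isomorphism $J_y\to E$. Finally $4(y^2-1)=\lambda_1\lambda_2$, and $\sqrt2\in K$ because $\mu_8\subset K$.
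\end{proof}

\subsection{The pencil $D_r$}
Let $K$ be a finite extension of $k$. Fix $y,z\in K\setminus\{\pm1\}$ and a square $\delta\in K^*$ such that
\begin{equation}\label{data}
y\ne\pm z,\qquad \delta^2=(y^2-1)(z^2-1).
\end{equation}
Let $(f,v)$ and $(g,v')$ be the coordinates on $J_y$ and $J_z$. On $B=J_y\times J_z$ consider the pencil
$$D_r:\ f=rg\qquad(r\in\PP^1).$$
It has eight simple base points, where $(f,g)=(0,0)$ or $(\infty,\infty)$. The members $D_0$ and $D_\infty$ are unions of fibres of the two projections. Every other member is a fibre product of two double covers of $\PP^1$. Their branch loci are different, since $y\ne\pm z$. So these members are geometrically integral.

Define a function $x$ of $r$ by
\begin{equation}\label{x}
r^2+r^{-2}=2yz+2\delta x.
\end{equation}
Let $Y=\mathbb A^1\setminus\{\pm1\}$, with coordinate $x$. Let $U\subset\mathbb G_m$ be its inverse image, and $\rho:U\to Y$ the resulting finite map. It is Galois with group $\{r\mapsto\pm r^{\pm1}\}$. Its branch points are
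$$x_\pm=(\pm1-yz)/\delta .$$
They lie in $Y$, because $\delta^2(x_\pm^2-1)=(y\mp z)^2$. The inertia group over $x_\pm$ is generated by $r\mapsto\pm1/r$.

The involution $\iota=-1$ of $B$ preserves $D_r$. The map $\pi=(t:u:v:w)=(f^2:1:v:rv')$ is $\iota$-invariant, and it sends $D_r$ to the curve $C_r\subset\PP^3$ defined by the quadrics
$$q_1=t^2-2ytu+u^2-v^2,\qquad q_2=r^{-2}t^2-2ztu+r^2u^2-w^2 .$$
By \eqref{x},
\begin{equation}\label{det}
\det(\xi q_1+q_2)=\xi\bigl((1-y^2)\xi^2+2\delta x\xi+1-z^2\bigr).
\end{equation}
The quadratic factor has discriminant $4\delta^2(x^2-1)$. So for $r\in U$ the two binary forms in $t,u$ have no common root. Then $D_r$ is smooth of genus five, and $C_r=D_r/\iota$ is smooth of genus one. The fixed points of $\iota$ on $D_r$ are the eight base points.

We take $(0:1:1:r)$ as the origin of $C_r$. A smooth intersection of two quadrics in $\PP^3$ with a rational point is isomorphic to the curve $\eta^2=\det(\xi q_1+q_2)$, which parametrizes the rulings of the quadrics containing it. By \eqref{det}, this is the quadratic twist of $M_x$ by $\delta$, and $\delta$ is a square. We thus obtain an isomorphism $C_r\cong M_x$ of elliptic curves over $K(r)$, and it extends over $U$. We fix it. The family $D\to U$ now has three morphisms
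$$\phi_1=\pi:D\to M_x,\qquad\phi_2:D\to J_y,\qquad\phi_3:D\to J_z .$$
Let $P_1,P_2,P_3$ be the marked points of their targets.

\subsection{Nonvanishing}
For the rest of this section we work over $\bar k$. Inside a separable closure of $\bar k(r)$, let $\Omega$ be the maximal extension of $\bar k(x)$ that is unramified over $Y$. The group $M_x[\ell]$ is constant over $\Omega$. The inertia groups over $x_+$ and $x_-$ generate the Galois group of $\rho$, so
\begin{equation}\label{deg4}
[\Omega(r):\Omega]=4.
\end{equation}

\begin{prop}\label{nonzero}
Let $\alpha\in H_1\otimes H_2\otimes H_3$ be nonzero. If $\ell=2$, assume that $\alpha(P_1,P_2,P_3)\ne0$. Then $I_D(\alpha)\ne0$ in $H^1(\Omega(r),\F_\ell)$.
\end{prop}

\begin{proof}[Proof for odd $\ell$]
Let $C\to U$ be the family of the $C_r$, and $V$ the local system of the groups $H^1(C_r,\F_\ell)$. It is the pull-back of the corresponding local system for $M_x$ on $Y$. The family $M_x$ is $2$-isogenous to $\eta^2=(\xi+2x)(\xi^2-4)$, which is the Legendre family. By Igusa's theorem \cite{I}, its monodromy modulo $\ell$ is $SL_2(\F_\ell)$. By \eqref{deg4}, the map $\pi_1(U)\to\pi_1(Y)$ is surjective. So $V$ is absolutely irreducible. Let $N$ be the kernel of this map. It is the image of the absolute Galois group of $\Omega(r)$.

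Let $\beta\in H_2\otimes H_3\subset H^2(B,\F_\ell)$ be nonzero. The class of $D_r$ is a sum of fibres, so $\beta\cdot D_r=0$. Thus $\pi_*(\beta|_D)\in H^2(C,\F_\ell)$ vanishes on the fibres of $C\to U$. Since $U$ is an affine curve, the Leray spectral sequence identifies it with a class
$$\nu_\beta\in H^1(U,V).$$

We first show that $\nu_\beta\ne0$. We have $\pi^*\pi_*(\beta|_D)=2\beta|_D$, so it suffices to show that $\beta|_D\ne0$. The surface $D$ is obtained by blowing up the base points on $B$ and removing finitely many members of the pencil. If $\beta|_D=0$, then the Gysin sequence, followed by push-forward to $B$, expresses $\beta$ as a combination of components of members. Each such component is a whole member or a fibre of a projection. Its K\"unneth component in $H_2\otimes H_3$ is therefore zero, which contradicts $\beta\ne0$.

Next we show that $\nu_\beta$ does not come from $Y$. Consider the involution
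$$h(f,v,g,v')=(1/f,\ v/f^2,\ 1/g,\ v'/g^2)$$
of $B$. On each factor it has a fixed point, so it acts by $-1$ on $H_2$ and on $H_3$. Hence $h^*\beta=\beta$. It maps $D_r$ to $D_{1/r}$, and induces the automorphism of $C$ that exchanges $t$ and $u$ and covers $r\mapsto1/r$. Therefore $h^*\nu_\beta=\nu_\beta$.

The identification $C=M_x\times_YU$ gives a second lift $\sigma$ of $r\mapsto1/r$ to $C$. As the $j$-invariant is not constant, $h$ and $\sigma$ differ by a translation and a sign. On the fibre over $r=1\in U$, the map $\sigma$ is the identity, while $h$ is a nontrivial involution with fixed points. So the sign is $-1$, and
$$\sigma^*\nu_\beta=-\nu_\beta\ne\nu_\beta .$$
Thus $\nu_\beta$ is not pulled back from $Y$. By the inflation-restriction sequence, the equivariant homomorphism $\nu_\beta|_N:N\to V$ is nonzero.

Take a basis $\beta_1,\dots,\beta_4$ of $H_2\otimes H_3$. The homomorphisms $\nu_{\beta_j}|_N$ are linearly independent, by what we have just proved. Since $V$ is absolutely irreducible, together they map $N$ onto $V^4$. Write $\alpha=\sum a_j\otimes\beta_j$. By the projection formula, $I_D(\alpha)=\pm\sum\langle a_j,\nu_{\beta_j}\rangle$ on $N$, where $\langle\ ,\ \rangle$ is the cup product on $V$. This homomorphism is nonzero.
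\end{proof}

\begin{proof}[Proof for $\ell=2$]
We write classes in $H^1(\Omega(r),\F_2)$ multiplicatively, modulo squares. Note that elements of $\bar k^*$ are squares. Let $m$ be a root of
\begin{equation}\label{m}
(1-y^2)m^4-2\delta xm^2+1-z^2=0 .
\end{equation}
Then $\bar k(m)$ contains $x$ and is unramified over $Y$. So $m\in\Omega$.

By \eqref{det}, the quadrics $q_1$, $q_2$ and $q_2-m^2q_1$ are three distinct cones containing $C_r$. Choose $c,c'\in\bar k$ with $c^2-2yc+1=c'^2-2zc'+1=0$. The linear forms $t-cu$, $t-c'r^2u$ and $w-mv$ define tangent planes to the three cones. Each cuts out on $C_r$ twice a divisor of degree two. These three divisors are pairwise inequivalent, because a cone is swept out by the lines spanned by the divisors in the corresponding class. Hence the functions
$$a_0=\frac{t-c'r^2u}{t-cu},\qquad a_1=\frac{w-mv}{t-cu}$$
represent a basis of $H_1$, up to factors in $\Omega(r)^*$.

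The function $a_0$ is defined over $\bar k(r)$, and so is its kernel in $M_x[2]$. Since $\rho$ extends to a map unramified over $x=\pm1$, the function $x^2-1$ is not a square in $\bar k(r)$. So $P_1$ is the only point of order two defined over this field. It follows that $a_0(P_1)=0$ and $a_1(P_1)=1$, as linear forms on $M_x[2]$. We can therefore write
$$\alpha=a_0\otimes\beta_0+a_1\otimes\beta_1,\qquad\beta_1(P_2,P_3)=1 .$$

We apply Lemma \ref{fixed}. The eight fixed points form two cosets of $\langle P_2\rangle\times\langle P_3\rangle$. One is this subgroup, where $t=0$, and on the other $u=0$. The sum of a bilinear form $\beta$ over either coset is $\beta(P_2,P_3)$. Its sum over all eight points is thus zero, so the factors in $\Omega(r)^*$ do not affect the formula.

The function $a_0$ takes the values $c'r^2/c$ and $1$ on the two cosets, and both are squares. So $I_D(a_0\otimes\beta_0)=1$. On the first coset, $\beta_1$ is nonzero only at $(P_2,P_3)$, where $a_1$ has the value $(r-m)/c$. On the second, $\beta_1$ is nonzero at an odd number of points, and $a_1$ takes the values $\pm r^{-1}\pm m$. Hence, for some $\epsilon=\pm1$,
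$$I_D(\alpha)=(r-m)(r^{-1}-\epsilon m)=\epsilon m(m_\epsilon-r_\epsilon),$$
where $m_\epsilon=m+\epsilon/m$ and $r_\epsilon=r+\epsilon/r$.

Put $\Theta=ym-z/m$. Equations \eqref{x} and \eqref{m} give $m_\epsilon^2-r_\epsilon^2=\Theta^2$, and so
$$2(m_\epsilon+\Theta)(m_\epsilon-r_\epsilon)=(m_\epsilon+\Theta-r_\epsilon)^2 .$$
For $i,j\in\{\pm1\}$, put $F_{i,j}=(y+i)m^2-(z+j)$. We obtain
$$I_D(\alpha)=m(m_\epsilon+\Theta)=F_{1,-\epsilon}$$
modulo squares. Moreover, for both signs we have the identities
\begin{equation}\label{FF}
-F_{1,\mp1}F_{-1,\pm1}=m^2r_{\pm1}^2=2\delta m^2(x-x_\mp).
\end{equation}
Since $y\ne\pm z$, the four polynomials $F_{i,j}$ have simple and pairwise distinct zeros. By \eqref{FF}, these zeros lie over $Y$. So no nonempty product of the $F_{i,j}$ is a square in $\Omega$. But \eqref{FF} also shows that
$$\Omega(r)=\Omega\bigl(\sqrt{F_{1,-1}F_{-1,1}},\ \sqrt{F_{1,1}F_{-1,-1}}\bigr).$$
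By Kummer theory, $F_{1,-\epsilon}$ is not a square in this field.
\end{proof}

\section{The one-cycles on products of elliptic curves}
In this section we pass from the generic member of the pencil to members defined over finite fields.

\begin{thm}\label{main}
Let $E_1,\dots,E_n$ be elliptic curves over a finite field of odd characteristic $p$, and let $X=E_1\times\dots\times E_n$. Then the map \eqref{cl} is surjective for every prime $\ell\ne p$.
\end{thm}

The proof rests on two lemmas. The first provides large isogeny classes.

\begin{lem}\label{large}
Let $E_1,E_2$ be ordinary elliptic curves over $k$ with $E_i[8\ell]\subset E_i(k)$, and let $\Lambda>0$. There is a finite extension $K/k$, of cardinality $Q$, with the following property. For $i=1,2$, the curves over $K$ that admit a $K$-isogeny to $E_i$ of degree prime to $2\ell$ have at least $\Lambda\sqrt Q$ distinct $j$-invariants.
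\end{lem}

\begin{proof}
Let $E$ be one of the two curves. Let $O=\End(E)$, let $\Delta$ be its discriminant, and let $\varphi=|\varphi|e^{\sqrt{-1}\theta}\in O$ be Frobenius. For $K/k$ of degree $n$, put
$$c_n=[O:\Z[\varphi^n]]=\frac{|\varphi^n-\bar\varphi^n|}{\sqrt{|\Delta|}}
=\frac{2\sqrt Q\,|\sin n\theta|}{\sqrt{|\Delta|}} .$$
This integer is prime to $p$, since $E$ is ordinary. Let $c_n'$ be its largest divisor prime to $2\ell$.

Let $d\mid c_n'$. Then $\varphi^n$ acts on $E[d]$ as a scalar, so every subgroup of $E[d]$ is defined over $K$. The $O$-module $E[d]$ is isomorphic to $O/dO$; see \cite{L}. The number of cyclic subgroups $G$ of order $d$ that generate it is
$$\frac{|(O/dO)^*|}{|(\Z/d\Z)^*|}=d\prod_{s\mid d}\Bigl(1-\Bigl(\frac{\Delta}{s}\Bigr)\frac1s\Bigr),$$
where $s$ runs over primes. For such a $G$ and each $s\mid d$, we can identify $T_sE$ with $O\otimes\Z_s$ so that $T_s(E/G)=d^{-1}(\Z+dO)\otimes\Z_s$. Hence $\End(E/G)=\Z+dO$, and the kernel of the dual isogeny $E/G\to E$ is the subgroup killed by the ideal $dO$. So $j(E/G)$ determines $d$, and it determines $G$ up to $O^*/\{\pm1\}$. This group has order at most three. Summing over $d$, we find at least
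\begin{equation}\label{count}
\frac13\prod_{s^e\|c_n'}\Bigl(1+\Bigl(s-\Bigl(\frac\Delta s\Bigr)\Bigr)\frac{s^e-1}{s-1}\Bigr)
\ \ge\ \frac{c_n'}3\prod_{s\mid c_n',\ (\frac{\Delta}{s})=-1}\Bigl(1+\frac2s\Bigr)
\end{equation}
distinct $j$-invariants.

We now choose $n$. Consider the primes $s\nmid2\ell p$ with $(\frac\Delta s)=-1$ such that neither $8$ nor $\ell^3$ divides $s+1$. They have density at least $\frac12-\frac14-\frac1{18}>0$. So for each $E_i$ we can choose a finite set $\Sigma_i$ of them for which $\prod_{s\in\Sigma_i}(1+2/s)$ is as large as we wish. Let $n_0$ be the least common multiple of the $s+1$ for $s\in\Sigma_1\cup\Sigma_2$, and take $n=n_0(1+2\ell b)$ with an integer $b\ge0$. For $E=E_i$ and $s\in\Sigma_i$, the image of $\varphi^n$ in $O/sO=\F_{s^2}$ lies in $\F_s$. Thus $s\mid c_n'$.

Write $n=n'n''$ with $n'\mid8\ell^3$ and $n''$ prime to $2\ell$. Since $\varphi\equiv\bar\varphi\equiv1$ modulo $2\ell O$, we have $c_n/c_{n'}\equiv\pm n''$ modulo $2\ell$. Hence $c_n/c_n'$ divides $c_{n'}$, which divides the fixed integer $c_{8\ell^3}$.

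Finally, $\varphi/\bar\varphi$ is not a root of unity. By Weyl's equidistribution theorem, the $b$ with $|\sin n\theta|<1/2$ have density $1/3$. So for some $b$ we have $|\sin n\theta|\ge1/2$ for both curves. Then $c_n'\ge\kappa\sqrt Q$ for both, with a constant $\kappa>0$ independent of $\Sigma_1$ and $\Sigma_2$. The lemma follows from \eqref{count}.
\end{proof}

\begin{lem}\label{sieve}
Let $E_1,E_2,E_3$ be elliptic curves over $k$, with $E_1$ and $E_2$ ordinary. Then condition {\rm(2)} of Lemma \ref{criterion} holds.
\end{lem}

\begin{proof}
Fix $\alpha\ne0$. Choose points $P_i\in E_i$ of order two, with $\alpha(P_1,P_2,P_3)\ne0$ if $\ell=2$. We may enlarge $k$, so we assume that every $E_i[8\ell]$ is rational. By Lemma \ref{normal}, we can take $E_3=J_z$, with $P_3$ the marked point and $z^2-1$ a fourth power.

Let $\widetilde Y\to Y$ be the finite \'etale cover that parametrizes the isomorphisms $M_x[2\ell]\to E_1[2\ell]$ sending the marked point to $P_1$. Enlarging $k$ again, we assume that its components are geometrically connected. All implied constants below depend only on $\widetilde Y$.

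\medskip\noindent\emph{Step 1: the two sets.}
Take $K$ as in Lemma \ref{large}, for a large $\Lambda$. A curve with a $K$-isogeny to $E_i$ of degree prime to $2\ell$ has rational $8\ell$-torsion, so Lemma \ref{normal} applies to it. We obtain the following sets.
\begin{itemize}
\item A set $\mathcal A\subset\widetilde Y(K)$ with $|\mathcal A|\ge\Lambda\sqrt Q$. At each of its points, the isomorphism $M_x[2\ell]\to E_1[2\ell]$ is induced by a $K$-isogeny.
\item A set $\mathcal B\subset K\setminus\{\pm1,\pm z\}$ with $|\mathcal B|\ge\Lambda\sqrt Q-2$. For each $y\in\mathcal B$, the element $y^2-1$ is a fourth power, and there is a $K$-isogeny $J_y\to E_2$ of degree prime to $2\ell$ sending the marked point to $P_2$.
\end{itemize}
For each $y\in\mathcal B$, fix such an isogeny, and a square $\delta$ satisfying \eqref{data}. Section 3 gives a cover $U_y\to Y$ with branch points $x_\pm(y)$. Put $T_y=U_y\times_Y\widetilde Y$, and let $\rho_y:T_y\to\widetilde Y$ be the projection.

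Over $T_y$, the $\ell$-torsion groups of $M_x,J_y,J_z$ are identified with those of $E_1,E_2,E_3$. So we have a class $I_D(\alpha)\in H^1(T_y,\F_\ell)$. Let $\chi_y$ be the associated character, for a fixed embedding of the additive group $\F_\ell$ in $\C^*$. It suffices to find $y\in\mathcal B$ and $R\in T_y(K)$ with
\begin{equation}\label{goal}
\rho_y(R)\in\mathcal A,\qquad\chi_y(\mathrm{Frob}_R)\ne1 .
\end{equation}
Indeed, the fibre $D_R$ then maps to $E_1,E_2,E_3$ through the chosen isogenies, and $I_{D_R}(\alpha)\ne0$.

\medskip\noindent\emph{Step 2: correlations.}
For $P\in\widetilde Y(K)$, put
$$\Phi_y(P)=-1+\sum_{R\in T_y(K),\ \rho_y(R)=P}\bigl(1-\chi_y(\mathrm{Frob}_R)\bigr).$$
Then $|\Phi_y|\le9$. On each component of $\widetilde Y$, away from $x_\pm(y)$, the function $\Phi_y$ is the difference of the Frobenius traces of the two Artin representations
$$\mathcal F_y=\rho_{y*}\C/\C,\qquad\mathcal G_y=\rho_{y*}\chi_y .$$
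They have ranks $3$ and $4$, and they are unramified on $\widetilde Y$ except above $x_\pm(y)$. They are tame everywhere, since the orders of their images involve only the primes $2$ and $\ell$.

Embed the function field over $\bar k$ of the component in $\Omega$. By \eqref{deg4}, the restrictions of $\rho_{y*}\C$ and $\mathcal G_y$ to the absolute Galois group of $\Omega$ are induced from the characters $1$ and $\chi_y$ of that of $\Omega(r)$. The second character is nontrivial by Proposition \ref{nonzero}. So neither $\mathcal F_y$ nor $\mathcal G_y$ has a nonzero invariant vector over $\Omega$. In other words, every irreducible geometric constituent of $\mathcal F_y\oplus\mathcal G_y$ is ramified at some point above $x_+(y)$ or $x_-(y)$.

Suppose that the sets $\{x_\pm(y)\}$ and $\{x_\pm(y')\}$ are disjoint. Then the representations attached to $y$ and to $y'$ have no geometric constituent in common. The tensor product of one with the dual of another thus has no geometric invariants. It is tame, and its rank and its number of ramification points are bounded. Its $L$-function is therefore a polynomial of bounded degree, and Weil's Riemann hypothesis for curves gives
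\begin{equation}\label{weil}
\sum_{P\in\widetilde Y(K)}\Phi_y(P)\overline{\Phi_{y'}(P)}=O(\sqrt Q).
\end{equation}

If $x_0=x_\pm(y')$, then $(y'z\mp1)^2=x_0^2(y'^2-1)(z^2-1)$. For each sign this is an equation of degree at most two in $y'$. It is not trivial, because it fails at $y'=1$. So for each $y$, the estimate \eqref{weil} holds for all but at most eight $y'$. For the remaining ones the sum is $O(Q)$.

\medskip\noindent\emph{Step 3: conclusion.}
Suppose that \eqref{goal} has no solution. Then $\Phi_y(P)=-1$ for all $P\in\mathcal A$ and $y\in\mathcal B$. Hence
$$|\mathcal A|\,|\mathcal B|^2\le\sum_{P\in\widetilde Y(K)}\Bigl|\sum_{y\in\mathcal B}\Phi_y(P)\Bigr|^2
=O\bigl(Q|\mathcal B|+\sqrt Q\,|\mathcal B|^2\bigr).$$
For $\Lambda\ge3$ we have $|\mathcal B|\ge\sqrt Q$, and so $|\mathcal A|=O(\sqrt Q)$. The implied constant does not depend on $\Lambda$. This contradicts $|\mathcal A|\ge\Lambda\sqrt Q$ when $\Lambda$ is large.
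\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $n=1$ is trivial, and $n=2$ is Tate's theorem \cite{Ta}. For $n=3$, either two of the curves are supersingular or two are ordinary. So the result follows from Lemmas \ref{criterion} and \ref{sieve}.

Let $n>3$. Decompose $H^{2n-2}(X,\Z_\ell(n-1))$ by the idempotents $e_{i_1}\otimes\dots\otimes e_{i_n}$. By the Hochschild--Serre sequence, a summand vanishes unless $\sum i_j$ is $2n-2$ or $2n-3$. In that case at most three of the $i_j$ differ from $2$. The summand is then pushed forward from a product of three of the factors, and so it is algebraic.
\end{proof}

\section{The products of elliptic curves from a birational viewpoint}
In this section we turn to the unramified cohomology group $H^3_\nr$. It consists of the classes in $H^3$ of the function field whose residues along all divisors vanish. We use three known results.

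\begin{thm}\label{known}
Let $X$ be a smooth projective variety over $k$.
\begin{enumerate}
\item {\rm(\cite[Th\'eor\`eme 2.2]{CK})} The quotient of $H^3_\nr(X,\Q_\ell/\Z_\ell(2))$ by its maximal divisible subgroup is the torsion subgroup of the cokernel of $\CH^2(X)\otimes\Z_\ell\to H^4(X,\Z_\ell(2))$.
\item {\rm(Kahn; see \cite[\S3]{CK})} If $X$ is an abelian threefold, then $H^3_\nr(X,\Q_\ell/\Z_\ell(2))$ is finite.
\item {\rm(\cite[\S18]{MS})} Bloch's map identifies the $\ell$-primary torsion of $\CH^2(\overline X)$ with the kernel of
$H^3(\overline X,\Q_\ell/\Z_\ell(2))\to H^3_\nr(\overline X,\Q_\ell/\Z_\ell(2))$.
\end{enumerate}
\end{thm}

\begin{thm}\label{unram}
Let $X$ be a product of three elliptic curves over a finite field of odd characteristic $p$, and let $\ell\ne p$. Then
$$H^3_\nr(X,\Q_\ell/\Z_\ell(2))=0,\qquad H^3_\nr(\overline X,\Q_\ell/\Z_\ell(2))=0,$$
and the $\ell$-primary torsion subgroup of $\CH^2(\overline X)$ is isomorphic to $(\Q_\ell/\Z_\ell)^{20}$.
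\end{thm}

\begin{proof}
The first group is divisible, by Theorem \ref{main} and Theorem \ref{known}(1). It is finite by Theorem \ref{known}(2), so it is zero.

An unramified class on $\overline X$ comes from the function field of $X_K$ for some finite extension $K$. There it has finitely many nonzero residues, and they vanish after a further finite extension. So the second group is zero too.

By Theorem \ref{known}(3), the $\ell$-primary torsion of $\CH^2(\overline X)$ is then all of $H^3(\overline X,\Q_\ell/\Z_\ell(2))\cong(\Q_\ell/\Z_\ell)^{20}$.
\end{proof}

\begin{thebibliography}{HLP}
\bibitem[BG]{BG} T. Beckmann and O. de Gaay Fortman, \emph{Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties}, Compos. Math. 159 (2023).
\bibitem[BST]{BST} J. Buhler, C. Schoen and J. Top, \emph{Cycles, $L$-functions and triple products of elliptic curves}, J. Reine Angew. Math. 492 (1997).
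\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67 (1999).
\bibitem[CK]{CK} J.-L. Colliot-Th\'el\`ene and B. Kahn, \emph{Cycles de codimension 2 et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory 11 (2013).
\bibitem[CSc]{CSc} J.-L. Colliot-Th\'el\`ene and F. Scavia, \emph{Sur la conjecture de Tate enti\`ere pour le produit d'une courbe et d'une surface $CH_0$-triviale sur un corps fini}, Rend. Circ. Mat. Palermo 72 (2023).
\bibitem[CSz]{CSz} J.-L. Colliot-Th\'el\`ene and T. Szamuely, \emph{Autour de la conjecture de Tate \`a coefficients $\Z_\ell$ pour les vari\'et\'es sur les corps finis}, Clay Math. Proc. 9 (2010).
\bibitem[G]{G} O. Gabber, appendix to J.-L. Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, Enseign. Math. 48 (2002).
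\bibitem[HM]{HM} R. Hain and M. Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu 4 (2005).
\bibitem[H]{H} B. Harris, \emph{Harmonic volumes}, Acta Math. 150 (1983).
\bibitem[HLP]{HLP} E. Howe, F. Lepr\'evost and B. Poonen, \emph{Large torsion subgroups of split Jacobians of curves of genus two or three}, Forum Math. 12 (2000).
\bibitem[I]{I} J. Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. 81 (1959).
\bibitem[L]{L} H. W. Lenstra, \emph{Complex multiplication structure of elliptic curves}, J. Number Theory 56 (1996).
\bibitem[MS]{MS} A. Merkurjev and A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem[O]{O} K. Oguiso, \emph{On Jacobian fibrations on the Kummer surfaces of the product of non-isogenous elliptic curves}, J. Math. Soc. Japan 41 (1989).
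\bibitem[PS]{PS} R. Parimala and V. Suresh, \emph{Degree 3 cohomology of function fields of surfaces}, Int. Math. Res. Not. (2016).
\bibitem[SS]{SS} F. Scavia and F. Suzuki, \emph{Vanishing of degree 3 unramified cohomology over finite fields}, arXiv:2609.36188.
\bibitem[S1]{S1} C. Schoen, \emph{An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields}, Math. Ann. 311 (1998).
\bibitem[S2]{S2} C. Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999).
\bibitem[ST]{ST} A. Shankar and J. Tsimerman, \emph{Unlikely intersections in finite characteristic}, Forum Math. Sigma 6 (2018).
\bibitem[Td]{Td} Y. Tadokoro, \emph{The harmonic volumes of hyperelliptic curves}, Publ. Res. Inst. Math. Sci. 41 (2005).
\bibitem[Ta]{Ta} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).
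\bibitem[Ti]{Ti} Z. Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, arXiv:2211.15915.
\bibitem[TX]{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.
\end{thebibliography}

\end{document}
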